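# A Woods Hole formula for ℓ-adic local systems on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frobenius permutes the $\ell$-adic local systems on a curve over a finite field, and the number of its fixed points behaves like a Lefschetz number. We show that, for generic tame semisimple local monodromy, the fixed points also satisfy the holomorphic Lefschetz formula for differential forms of every degree. The role of the Hodge filtration is played by the perverse Leray filtration of the Hitchin system. Equivalently, this filtration computes exactly the first moment of the adjoint $L$-functions of $\mathrm{GL}_n$.

**Contents.** 1. Introduction. 2. Background. 3. Indecomposable parabolic bundles. 4. Adjoint $L$-functions. 5. Spectral curves with generic residues. 6. Main theorems. 7. Appendix: rank two.

## 1. Introduction

Let $f$ be a holomorphic self-map of a compact complex manifold $Y$, with nondegenerate fixed points. The Lefschetz formula recovers their number from the action of $f$ on cohomology. The Woods Hole formula [AB] refines this along the Hodge filtration:

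$$\sum_{f(y)=y}\frac{\operatorname{tr}(df\mid \bigwedge^iT_yY)}{\det(1-df\mid T_yY)}=\sum_j(-1)^j\operatorname{tr}\big(f^*\mid H^j(Y,\Omega^i)\big).\tag{1.1}$$

The alternating sum over $i$ gives back the number of fixed points.

Now let $X$ be a smooth projective geometrically connected curve of genus $g$ over a finite field $k=\mathbb F_q$ of characteristic $p$. Pullback by Frobenius permutes the irreducible $\overline{\mathbb Q}_\ell$-local systems of rank $n$ on $\overline X=X\otimes\overline k$. It does the same on a punctured curve, for suitably prescribed local monodromies.

This permutation is not a morphism of an algebraic moduli space. Nevertheless, Drinfeld [Dr] found that in rank two its fixed points are counted by a formula of Lefschetz type, and Deligne [De2] conjectured that this holds in general. Cases have been proved by Deligne and Flicker [DF], by Arinkin [De2, Thm. 3.5], and by Yu [Yu1, Yu2], who expresses the count through Higgs bundles. See [Is] for a $p$-adic analytic approach.

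These results concern the *number* of fixed points. We ask for the analogue of (1.1). Its left hand side has a clear meaning. The tangent space at a local system $\sigma$ is

$$T_\sigma=H^1(\overline X,\jmath_*\operatorname{End}\sigma),$$

where $\jmath$ is the inclusion of the punctured curve. If $\sigma$ is fixed, the differential is the geometric Frobenius $F$ acting on $T_\sigma$. By Deligne and Lafforgue its eigenvalues have absolute value $\sqrt q$, so every fixed point is nondegenerate. The problem is to find the right hand side.

In rank one, $T_\sigma=H^1(\overline X)$ for every $\sigma$. By class field theory there are $\det(1-F\mid H^1(\overline X))$ fixed points. The left hand side is therefore the trace of $F$ on $\bigwedge^iH^1(\overline X)$, which is the $i$-th cohomology of the Jacobian.

In higher rank the Jacobian is replaced by the moduli space $M$ of stable Higgs bundles of rank $n$ and degree $d$ prime to $n$. Its cohomology carries the perverse Leray filtration $P$ of the Hitchin map, indexed so that it is centred at $\frac12\dim M$.

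We begin with the case corresponding to the twisted character variety. Fix $v\in X(k)$ and suppose that $n$ divides $q-1$. Let $\mathcal L^F$ be the set of Frobenius-fixed rank $n$ local systems on $\overline X\setminus v$ whose inertia at $v$ acts by scalars, through a given character of order $n$. For these, $\operatorname{End}\sigma$ is unramified everywhere.

**Theorem 1.1.** *Assume $p>n$. Then for every $i$,*

$$\sum_{\sigma\in\mathcal L^F}\frac{\operatorname{tr}(F\mid\bigwedge^iT_\sigma)}{\det(1-F\mid T_\sigma)}=\sum_j(-1)^j\operatorname{tr}\Big(F^{-1}\ \Big|\ \mathrm{Gr}^P_iH^{i+j}(\overline M,\overline{\mathbb Q}_\ell)(i)\Big).\tag{1.2}$$

Over $\mathbb C$, the $P=W$ theorem [dCHM, MaS, HMMS] identifies $P$ with the weight filtration of the character variety. The cohomology of that variety is of Hodge–Tate type [Sh]. So the complex counterpart of $\mathrm{Gr}^P_iH^{i+j}(M)$ is $H^j(\Omega^i(\log))$ of a normal crossings compactification of the space of local systems. In this sense (1.2) has exactly the shape of (1.1), and is an arithmetic form of $P=W$.

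The same formula holds with more ramification. Let $S\subset X(k)$ be finite and nonempty. At each $v\in S$ prescribe the local monodromy to be a sum of characters of $k^\times$, with multiplicities $\mu_v$, in general position. Precise definitions are in §2.2 and §2.5.

**Theorem 1.2.** *Assume $p>n$. Formula (1.2) holds when $\mathcal L^F$ is the set of Frobenius-fixed local systems with this local monodromy, and $M$ is the moduli space of parabolic Higgs bundles of type $\mu$.*

Let $\pi$ be a cuspidal representation attached to $\sigma$. Then

$$\det(1-q^{-s}F\mid T_\sigma)=(1-q^{-s})(1-q^{1-s})\,L(s,\pi\times\tilde\pi).$$

Up to a factor independent of $\sigma$, the number $\det(1-F\mid T_\sigma)$ is the residue of this $L$-function at $s=1$. Thus Theorem 1.2 evaluates the harmonically weighted first moment of $L(s,\pi\times\tilde\pi)$, for all $s$ and with no error term. Conversely, these $L$-functions determine the dimensions of the graded pieces of $P$.

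**Corollary 1.3.** *The left hand side of (1.2) for the iterate $F^r$ equals $\sum_j(-1)^j\sum_{\alpha\in\mathfrak A_{ij}}\alpha^r$. Here $\mathfrak A_{ij}$ is a multiset of $\dim\mathrm{Gr}_i^PH^{i+j}(\overline M)$ Weil numbers of absolute value $q^{(i-j)/2}$, independent of $r$. In particular these sums determine all the numbers $\dim\mathrm{Gr}_i^PH^{i+j}(\overline M)$.*

In rank two the sum can be written in terms of the zeta function $Z(z)$ of $X$.

**Proposition 1.4.** *In the situation of Theorem 1.1 with $n=2$, write $\operatorname{End}^0\sigma$ for the trace-free endomorphisms. Then*

$$\sum_{\sigma\in\mathcal L^F}\frac{L(z,\operatorname{End}^0\sigma)}{\det(1-F\mid T_\sigma)}=Z(z^2)+z^{2g-2}\Big(Z(qz^2)-\frac{Z(z)+Z(-z)}2\Big).$$

The four terms match those of the rank two mixed Hodge polynomial of Hausel and Rodriguez-Villegas [HV]. The formula is also a function field relative of Zagier's formula for symmetric square $L$-functions [Za].

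The proof compares both sides of (1.2) with a count of bundles with a section.

On the left, we start from Arinkin's observation that the relevant automorphic forms live on the absolutely indecomposable parabolic bundles. We integrate their kernel against the mirabolic Eisenstein series. This is the idea of Zagier and Jacquet [Za, JZ]; see [Ya] for $\mathrm{GL}_n$. The Eisenstein series counts sections, and Riemann–Roch determines the ramified local factors.

On the right, a Higgs bundle with a section is a point of a Hilbert scheme of its spectral curve. The support theorems of Maulik–Yun [MY], Migliorini–Shende [MS] and Migliorini–Shende–Viviani [MSV] recover the perverse filtration from these Hilbert schemes. They apply only to reduced curves, so we deform the residues of the Higgs field until every spectral curve is integral, and return to $M$ by Springer theory.

This deformation is modelled on arguments for quivers, due to Crawley-Boevey, Van den Bergh and Nakajima [CV] and to Hausel, Letellier and Rodriguez-Villegas [HLV1, HLV2]. Without sections, the comparison between indecomposable bundles and Higgs bundles is in [Sc, DGT]; see also [Yu2]. The use of sheaves with sections to compute $P$ for the Hitchin system was proposed in [CDP].

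Genericity is essential to our argument, because it removes the continuous spectrum. We do not treat Drinfeld's untwisted case, or wild ramification.

## 2. Background

### 2.1. Notation

Throughout, $n\ge2$ and $p>n$. A bar denotes base change to $\overline k$. Traces on complexes and on graded spaces are alternating. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ and a nontrivial additive character $\psi$ of $k$. We write $\omega$ for the canonical bundle of $X$, and $\chi(E)=h^0(E)-h^1(E)$.

For each $v\in S$ we fix positive integers $\mu_{v,1},\mu_{v,2},\dots$ with sum $n$. We set

$$\gamma=n^2(g-1)+1+|S|\binom n2,\qquad b_v=\sum_t\binom{\mu_{v,t}}2,\qquad b=\sum_vb_v,\qquad N=\gamma-b.$$

Let $\mathfrak S=\prod_v\mathfrak S_n$, and let $\mathfrak S_\mu=\prod_{v,t}\mathfrak S_{\mu_{v,t}}\subset\mathfrak S$.

### 2.2. Local systems with generic monodromy

For each $v\in S$ let $\eta_{v,1},\eta_{v,2},\dots$ be distinct characters of $k^\times$. We assume that they are **generic**. This means that $\prod\eta_{v,t}^{\mu_{v,t}}=1$, and that

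$$\prod_{v,t}\eta_{v,t}^{\mu'_{v,t}}\neq1\tag{2.1}$$

whenever $0\le\mu'_{v,t}\le\mu_{v,t}$ and the sums $\sum_t\mu'_{v,t}$ all equal one integer $m$ with $0<m<n$.

By local class field theory, the $\eta_{v,t}$ are characters of the inertia group at $v$. Let $\mathcal L^F$ be the set of isomorphism classes of Frobenius-fixed local systems on $\overline X\setminus S$ whose restriction to inertia at each $v$ is $\bigoplus_t\eta_{v,t}^{\oplus\mu_{v,t}}$. Theorem 1.1 is the case $S=\{v\}$, $\mu_v=(n)$.

The local characters of a tame rank one local system have trivial product. Applying this to the determinant of a subsheaf, (2.1) shows that every $\sigma\in\mathcal L^F$ is irreducible. Its Weil structure is therefore unique up to a scalar, and $F$ acts canonically on $T_\sigma$. The Grothendieck–Ogg–Shafarevich formula and the trace formula give

$$\dim T_\sigma=2N,\qquad L_\sigma(z):=L(z,\jmath_*\operatorname{End}\sigma)=\frac{\det(1-zF\mid T_\sigma)}{(1-z)(1-qz)}.\tag{2.2}$$

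### 2.3. Perverse Leray filtrations

Let $f:Y\to V$ be projective, with $Y$ smooth of pure dimension $y$. Put

$$K_j(f)={}^p\mathcal H^{y+j}(Rf_*\overline{\mathbb Q}_\ell)[-y-j].$$

By the decomposition theorem [BBD], $Rf_*\overline{\mathbb Q}_\ell\cong\bigoplus_jK_j(f)$ over $\overline k$.

**Lemma 2.1.** *Suppose $V$ is smooth. Let $\iota:V'\to V$ be a smooth closed subvariety of codimension $c$, such that the scheme $f^{-1}(V')$ is smooth of codimension $c$ in $Y$. Let $f'$ be the restriction of $f$ over $V'$. Then the natural map $\iota^*K_j(f)(-c)[-2c]\to\iota^!K_j(f)$ is an isomorphism, and $\iota^*K_j(f)=K_j(f')$.*

*Proof.* The natural map is an isomorphism for $Rf_*\overline{\mathbb Q}_\ell$, by base change and purity for smooth pairs. Hence it is one for each geometric direct summand.

The functors $\iota^*$ and $\iota^![2c]$ have perverse amplitudes $[-c,0]$ and $[-2c,-c]$. So $\iota^*$ sends each ${}^p\mathcal H^{y+j}(Rf_*\overline{\mathbb Q}_\ell)$ into perverse degree $-c$. This gives the second claim. ∎

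We also use the contraction lemma; see [Br].

**Fact 2.2.** *Let $\mathbb G_m$ act with positive weights on a vector space $V$ with origin $o$, and let $K$ be an equivariant complex on $V$. The natural maps $R\Gamma(\overline V,K)\to o^*K$ and $o^!K\to R\Gamma_c(\overline V,K)$ are isomorphisms.*

### 2.4. Hilbert schemes of planar curves

For a curve $C$ over $k$ put $Z_H(C,z)=\sum_m\#C^{[m]}(k)\,z^m$. In this subsection curves are projective, geometrically integral and locally planar, with all multiplicities less than $p$.

**Theorem 2.3** ([MY, Thm. 2.4, Prop. 2.12]; [MS] over $\mathbb C$). *For a projective versal family of such curves over a connected base, the relative Hilbert schemes and relative compactified Jacobians have smooth total spaces. Every simple summand of the direct images of their constant sheaves has full support.*

The hypotheses of [MY] are the smoothness of the relative Hilbert schemes and a codimension bound for the $\delta$-strata. Both hold for versal families; see [MSV, §1 and §2.3].

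We need the following consequence. Compare [MY, Prop. 2.15].

**Proposition 2.4.** *Let $\mathcal C\to B$ be a projective flat family of such curves, of arithmetic genus $\gamma$, over a smooth base. Suppose that its compactified Jacobian $f:\overline J\to B$, in some degree, has smooth total space. Then for $a\in B(k)$,*

$$(1-z)(1-qz)\,Z_H(\mathcal C_a,z)=\sum_jz^{j+\gamma}\operatorname{tr}(F\mid K_j(f)_a).$$

*Proof.* Suppose first that the family is versal. By Theorem 2.3, all the perverse sheaves involved are intermediate extensions from the locus of smooth curves. Over that locus, Macdonald's formula expresses the direct images of the symmetric products through those of the Jacobian, as local systems over $k$. We take intermediate extensions, and then traces.

In general, near $a$ we embed the family in $\mathbb P^r$ by a line bundle without higher cohomology. The family is then pulled back along a map $B\to V$. Here $V$ is the open subset of the Hilbert scheme of $\mathbb P^r$ parametrizing curves as above with $H^1(\mathcal O(1))=0$. The universal family over $V$ is versal. Now apply Lemma 2.1 to the graph $B\subset B\times V$. ∎

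### 2.5. Higgs bundles

Fix $d$ prime to $n$. Let $M'$ be the moduli space of stable pairs $(E,\theta)$, where $E$ has rank $n$ and degree $d$, and $\theta:E\to E\otimes\omega(S)$. It is quasi-projective, and the Hitchin map

$$h':M'\to A=\bigoplus_{i=1}^nH^0(X,\omega(S)^{\otimes i})$$

is proper [Ni].

A point $a\in A$ defines a spectral curve $C_a$. It is locally planar, of arithmetic genus $\gamma$, with multiplicities at most $n$. If $C_a$ is integral, pairs with characteristic polynomial $a$ correspond to rank one torsion-free sheaves on $C_a$ [BNR]. Over this locus $h'$ is a relative compactified Jacobian.

Let $\mathfrak g_0=\{(x_v)\in\mathfrak{gl}_n^S:\sum\operatorname{tr}x_v=0\}$, and let $\mathfrak t_0$ be its diagonal part. Trivializations of the fibres $E_v$, $v\in S$, form a torsor $\widetilde M'\to M'$ under $\mathrm{GL}_n^S/\mathbb G_m$. By the residue theorem, the residues of $\theta$ define a map $\widetilde M'\to\mathfrak g_0$.

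**Lemma 2.5.** *The variety $M'$ is smooth of pure dimension $n^2(2g-2+|S|)+1$, and the map $\widetilde M'\to\mathfrak g_0$ is smooth.*

*Proof.* The deformation complex of $(E,\theta)$ is $\mathcal D=[\mathcal End\,E\to\mathcal End\,E\otimes\omega(S)]$. Its Serre dual is $\mathcal D'=[\mathcal End\,E(-S)\to\mathcal End\,E\otimes\omega]$. A stable pair has only scalar endomorphisms. So $\mathbb H^0(\mathcal D')=0$, hence $\mathbb H^2(\mathcal D)=0$. This gives the first claim.

The tangent space of $\widetilde M'$ is $\mathbb H^1$ of $[\mathcal End\,E(-S)\to\mathcal End\,E\otimes\omega(S)]$. This complex contains $\mathcal D'$, with quotient $\mathfrak{gl}_n^S[-1]$. So the cokernel of the differential of the residue map in $\mathfrak{gl}_n^S$ embeds in $\mathbb H^2(\mathcal D')=\mathbb H^0(\mathcal D)^*$, which is a line. The image of the differential is therefore $\mathfrak g_0$. ∎

A **flag of type $\mu$** on $E$ is a filtration of each $E_v$, $v\in S$, with graded pieces of dimensions $\mu_{v,t}$. Let $M$ be the variety of points of $M'$ together with a flag of type $\mu$, such that the residues preserve the flag and vanish on its graded pieces. This is the moduli space of parabolic Higgs bundles for small weights. For $S=\{v\}$ and $\mu_v=(n)$ it is the usual moduli space of Higgs bundles.

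The map $M\to M'$ is pulled back from the moment map of the cotangent bundle of the variety of flags. By Lemma 2.5, $M$ is therefore smooth of pure dimension $2N$. Write $h:M\to A$ for its Hitchin map. Our normalization of the perverse filtration is

$$\mathrm{Gr}_i^PH^m(\overline M)=H^m(\overline A,K_{i-N}(h)).$$

## 3. Indecomposable parabolic bundles

A **parabolic bundle** $\mathbf E$ is a rank $n$ bundle $E$ on $X$, of any degree, with a flag of type $\mu$. It is **absolutely indecomposable** if $\operatorname{End}\mathbf E$ modulo its radical is $k$. By the Wedderburn–Malcev theorem, this is equivalent to $k$ being the only étale subalgebra of $\operatorname{End}\mathbf E$. Subalgebras always contain $1$.

The group $\operatorname{Aut}\mathbf E$ has the character

$$\eta_{\mathbf E}(y)=\prod_{v,t}\eta_{v,t}\big(\det(y\mid\mathrm{gr}_tE_v)\big).$$

For an étale $k$-algebra $B$, let $m(B)$ be the value at $(k,B)$ of the Möbius function of its poset of subalgebras. A **Jordan pair** in an algebra is a pair $(B,\nu)$, where $B$ is an étale subalgebra and $\nu$ is a nilpotent element commuting with $B$.

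**Lemma 3.1.** *The character $\eta_{\mathbf E}$ is trivial if and only if $\mathbf E$ is absolutely indecomposable. Summing over the Jordan pairs in $\operatorname{End}\mathbf E$, we have*

$$(q-1)\sum_{(B,\nu)}m(B)=\begin{cases}|\operatorname{Aut}\mathbf E|&\text{if }\mathbf E\text{ is absolutely indecomposable,}\\0&\text{otherwise.}\end{cases}$$

*Proof.* The character is trivial on scalars and on unipotent elements. We claim that it is nontrivial on $B^\times$ for every étale subalgebra $B\ne k$.

If $B$ has an idempotent $e\neq0,1$, evaluate on $1-e+\lambda e$ for $\lambda\in k^\times$. We obtain the character (2.1) with $\mu'_{v,t}$ equal to the rank of $e$ on $\mathrm{gr}_tE_v$. If $B$ is a field of degree $r>1$, we obtain the character (2.1) for $\mu'=\mu/r$, composed with the norm, which is surjective. This proves the claim, and with it the first assertion.

By Möbius inversion, the sum of $\eta_{\mathbf E}(s)$ over the units $s$ with $k[s]=B$ is $(q-1)m(B)$. By the Jordan decomposition $y=s(1+\nu)$, the left hand side of the formula is therefore $\sum_{y\in\operatorname{Aut}\mathbf E}\eta_{\mathbf E}(y)$. ∎

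**Lemma 3.2.** *If $\mathbf E$ is indecomposable, over $k$ or over $\overline k$, then consecutive Harder–Narasimhan slopes of $E$ differ by at most $2g-2+|S|$.*

*Proof.* Suppose that there is a larger gap at $E'\subset E$. By Serre duality, $H^1(\mathcal Hom(E/E',E')(-S))=0$. So $E'$ has a complement in $E$, and the fibres of the complement over $S$ can be prescribed. Choose them using bases of the $E_v$ adapted both to $E'_v$ and to the flag. This decomposes $\mathbf E$. ∎

Thus the absolutely indecomposable parabolic bundles of each degree form a bounded family, and those of very negative degree have no sections. We may therefore define a Laurent series, summing over their isomorphism classes:

$$D(z)=\sum_{\mathbf E}\frac{q^{h^0(E)}-1}{q-1}\,z^{\chi(E)}.$$

## 4. Adjoint $L$-functions

In this section we prove the following formula. The hypothesis $p>n$ is not used.

**Theorem 4.1.**

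$$\sum_{\sigma\in\mathcal L^F}\frac{\det(1-zF\mid T_\sigma)}{\det(1-F\mid T_\sigma)}=z^{N-1}(1-z)(1-qz)\,D(z).$$

### 4.1. The space of automorphic forms

This subsection follows Arinkin's argument [De2, Thm. 3.5].

Write $G=\mathrm{GL}_n$, and let $\mathbb O\subset\mathbb A$ be the integral adèles and the adèles of $k(X)$. For $x\in G(\mathbb A)$, let $E$ be the bundle whose sections are the row vectors $\xi\in k(X)^n$ with $\xi x$ integral. Then $q^{-\deg E}=|\det x|$.

Let $\mathbf K\subset G(\mathbb O)$ be the stabilizer of a standard flag of type $\mu$, so that its reductions at $S$ are block upper triangular. The $\eta_{v,t}$ define a character $\eta$ of $\mathbf K$. The groupoid $G(k(X))\backslash G(\mathbb A)/\mathbf K$ is the groupoid of parabolic bundles.

Fix an idèle $\varepsilon$ of degree one. Let $\mathcal A$ be the space of functions on $G(k(X))\backslash G(\mathbb A)/\varepsilon^{\mathbb Z}$ which transform under $\mathbf K$ by $\eta$. Such a function can be nonzero at $\mathbf E$ precisely when $\eta_{\mathbf E}$ is trivial. By Lemmas 3.1 and 3.2, $\mathcal A$ has a finite orthogonal basis indexed by the absolutely indecomposable $\mathbf E$ with $0\le\chi(E)<n$. The norm is

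$$\|\varphi\|^2=\sum_{0\le\chi(E)<n}\frac{|\varphi(\mathbf E)|^2}{|\operatorname{Aut}\mathbf E|}.$$

We use Lafforgue's theorem [La]. Cuspidal representations of $G(\mathbb A)$ with central character of finite order correspond bijectively to irreducible rank $n$ local systems, on open subsets of $X$, with determinant of finite order. The bijection is compatible at every place with the local correspondence and with $L$-factors of pairs.

**Lemma 4.2.** *The space $\mathcal A$ has an orthonormal basis of pure tensors $\varphi_\pi$, lying in distinct cuspidal representations $\pi$. The Langlands correspondence maps the set of these $\pi$ onto $\mathcal L^F$, and every fibre has $n$ elements.*

*Proof.* We first show that every $\varphi\in\mathcal A$ is cuspidal. Let $\varphi'$ be its constant term along the standard parabolic with Levi subgroup $\mathrm{GL}_m\times\mathrm{GL}_{n-m}$. By the Iwasawa and Bruhat decompositions, it suffices to evaluate $\varphi'$ at points $lw$. Here $l$ lies in the adelic Levi subgroup, and $w$ is a tuple of permutation matrices at $S$.

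For $y=\operatorname{diag}(\lambda I_m,I_{n-m})$ with $\lambda\in k^\times$, we have

$$\varphi'(lw)=\varphi'(ylw)=\eta(w^{-1}yw)\,\varphi'(lw).$$

By (2.1), $\varphi'(lw)=0$. So, by multiplicity one, $\mathcal A$ is the orthogonal sum of the $(\mathbf K,\eta)$-eigenspaces of the cuspidal $\pi$ on which $\varepsilon$ acts trivially.

Next let $\pi_v$, $v\in S$, be a generic irreducible representation. If it has an $\eta$-eigenvector, its cuspidal support consists of tame characters which restrict to the $\eta_{v,t}$, with multiplicities $\mu_{v,t}$ [Ro]. A generic representation with this support is fully induced from twisted Steinberg representations [Ze]. Its invariants under the first congruence subgroup are then induced from the corresponding Steinberg representations over $k$.

By Mackey's formula, the $\eta$-eigenspace is a line if all these Steinberg factors have rank one, and is zero otherwise. Thus the eigenspace is a line exactly when the parameter of $\pi_v$ has the local monodromy of §2.2.

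Finally, each $\sigma\in\mathcal L^F$ is irreducible. So it has exactly $n$ Weil structures whose determinant is trivial on $\varepsilon$, and these are pairwise non-isomorphic. Their determinants have finite order, so they are local systems on $X\setminus S$ [De1, 1.3.14]. Lafforgue's theorem completes the proof. ∎

Put $\rho_\pi(\mathbf E)=|\varphi_\pi(\mathbf E)|^2/|\operatorname{Aut}\mathbf E|$. The matrix comparing our two orthonormalized bases of $\mathcal A$ is unitary. Hence

$$\sum_{0\le\chi(E)<n}\rho_\pi(\mathbf E)=1\quad\text{for each }\pi,\qquad\sum_\pi\rho_\pi(\mathbf E)=1\quad\text{for each absolutely indecomposable }\mathbf E.\tag{4.1}$$

It follows that $D(z)=\sum_\pi I_\pi(z)$, where

$$I_\pi(z)=\sum_{\mathbf E}\rho_\pi(\mathbf E)\,\frac{q^{h^0(E)}-1}{q-1}\,z^{\chi(E)}.$$

### 4.2. The Rankin–Selberg integral

**Lemma 4.3.** *If $\pi$ corresponds to $\sigma$, then $I_\pi(z)=z^{1-N}c_\pi(z)L_\sigma(z)$ for a polynomial $c_\pi$.*

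*Proof.* Choose a rational differential $\beta$ on $X$ with a simple pole at each point of $S$. Together with $\psi$, it defines a character of $k(X)\backslash\mathbb A$. Let $U$ be the upper unitriangular group, and let $W=\prod_uW_u$ be the Whittaker function of $\varphi_\pi$, where $u$ runs over the places of $X$.

Put $z=q^{-s}$ with $s$ large. Up to a constant, $z^{n(g-1)}I_\pi(z)$ is

$$\int_{G(k(X))\backslash G(\mathbb A)}|\varphi_\pi(x)|^2\sum_{\xi\ne0}\mathbf 1_{\mathbb O^n}(\xi x)\,|\det x|^s\,dx.$$

This unfolds [JS, §4] to a constant multiple of $\prod_uJ_u(z)$, where

$$J_u(z)=\int_{U(k(X)_u)\backslash G(k(X)_u)}|W_u(x)|^2\,\mathbf 1_{\mathcal O_u^n}(e_nx)\,|\det x|^s\,dx.$$

Let $L_u$ be the local factor of $L(s,\pi\times\tilde\pi)=L_\sigma(z)$. We use two standard facts.

* The ratio $J_u/L_u$ is a Laurent polynomial in $z$ [JPS, Thm. 2.7].
* If $\pi_u$ and the additive character are unramified, then $J_u=L_u$ with the usual normalizations [JS, §2].

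Let $u\notin S$, let $\varpi$ be a uniformizer, and put $r=\operatorname{ord}_u\beta$. Translation by $\operatorname{diag}(\varpi^{(n-1)r},\dots,\varpi^r,1)$ reduces us to an unramified additive character. So $J_u/L_u$ is a constant times $z^{-\binom n2r\deg u}$. The product of these monomials over $u\notin S$ is $z^{-\binom n2(2g-2+|S|)}$. Moreover

$$n(1-g)-\binom n2(2g-2+|S|)+b=1-N.$$

It therefore remains to show that $J_v\in z^{b_v}\mathbb C[[z]]$ for $v\in S$.

By the Iwasawa decomposition, we must prove the following. If $\lambda\in\mathbb Z^n$ has $\lambda_n\ge0$, and the function $\kappa\mapsto W_v(\varpi^\lambda\kappa)$ on $G(\mathcal O_v)$ is nonzero, then $\sum\lambda_i\ge b_v$.

This function factors through $G(k)$. The additive character at $v$ is trivial on $\varpi\mathcal O_v$ and nontrivial on $\mathcal O_v$. Hence $\lambda_1\ge\dots\ge\lambda_n$. On the left, the function transforms by a character of $U(k)$, which is nontrivial on the $i$-th simple root subgroup when $\lambda_i=\lambda_{i+1}$. On the right, it transforms by $\eta$ under the block upper triangular group $P_v$.

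By the Bruhat decomposition the function is nonzero at some permutation matrix $w$. Colour each index $i$ by the number of the block of $wP_vw^{-1}$ which contains it. Suppose $\lambda_i=\lambda_{i+1}$. Since $\eta$ is trivial on unipotent elements, the $i$-th simple root subgroup cannot lie in $wP_vw^{-1}$. So the colour strictly decreases from $i$ to $i+1$.

Indices of the same colour therefore carry distinct integers $\lambda_i\geq 0$. This gives $\sum\lambda_i\ge\sum_t\binom{\mu_{v,t}}2=b_v$. ∎

**Corollary 4.4.** *Let $\mathbf E$ be absolutely indecomposable. If $\chi(E)\le-N$ then $h^0(E)=0$. If $\chi(E)\ge N$ then $h^1(E)=0$.*

*Proof.* By Lemma 4.3, $D(z)\in z^{1-N}\mathbb C[[z]]$. All the terms defining $D$ are nonnegative, so the first claim follows. For the second, apply the first to $E^\vee\otimes\omega$ with the dual flag. This only reverses the order of the pairs $(\mu_{v,t},\eta_{v,t})$. ∎

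**Proposition 4.5.** *The polynomial $c_\pi$ is the constant $1/\big(n\det(1-F\mid T_\sigma)\big)$.*

*Proof.* Put $\rho_e=\sum_{\chi(E)=e}\rho_\pi(\mathbf E)$. This sequence has period $n$, and by (4.1) its mean is $1/n$. By Corollary 4.4, for $e\ge N$ the coefficient of $z^e$ in $I_\pi$ is

$$\rho_e\,\frac{q^e-1}{q-1}.\tag{4.2}$$

Now consider the Laurent polynomial

$$(1-z)(1-qz)I_\pi(z)=z^{1-N}c_\pi(z)\det(1-zF\mid T_\sigma).\tag{4.3}$$

By (4.2), for $e\ge N+2$ its coefficient of $z^e$ has the form $\alpha_eq^e+\alpha'_e$, with $\alpha_e$ and $\alpha'_e$ periodic. This vanishes for large $e$, so $\alpha_e=\alpha'_e=0$. Hence (4.3) has degree at most $N+1$. The determinant has degree $2N$, so $c_\pi$ is constant.

By (4.2) again, the rational function $(1-z)I_\pi(z)$ takes the value $-1/\big(n(q-1)\big)$ at $z=1$. Setting $z=1$ in (4.3) gives $1/n=c_\pi\det(1-F\mid T_\sigma)$. ∎

*Proof of Theorem 4.1.* Sum (4.3) over $\pi$, using Lemma 4.2 and Proposition 4.5. ∎

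## 5. Spectral curves with generic residues

In this section we assume that $q$ is large in terms of $n$ and $|S|$.

Call $\tau=(\tau_{v,i})\in\mathfrak t_0(\overline k)$ **generic** if the entries of each $\tau_v$ are distinct, and

$$\sum_v\sum_{i\in I_v}\tau_{v,i}\neq0\qquad\text{whenever all }|I_v|\text{ equal some }m\text{ with }0<m<n.$$

These conditions remove finitely many hyperplanes from $\mathfrak t_0$. For $w\in\mathfrak S$, the fixed points of $w\circ\mathrm{Fr}$ are a $k$-form of $\mathfrak t_0$. Since $q$ is large, we may choose a generic fixed point $\tau_w$.

Let $A_\tau\subset A$ be the locus where the residue at each $v$ has characteristic polynomial $\prod_i(T-\tau_{v,i})$. For $\tau=\tau_w$ it is defined over $k$.

If $\tau$ is generic, every spectral curve over $A_\tau$ is geometrically integral. Indeed, suppose the characteristic polynomial had a factor of degree $m$ with $0<m<n$. The first coefficient of that factor would be a section of $\omega(S)$ whose residues have nonzero sum.

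### 5.1. Counting Higgs fields

We use the formula of Springer, Kazhdan and Letellier for the Fourier transform of a regular semisimple orbit; see [Le] and [HLV1, §2.5].

Let $x\in\mathfrak{gl}_n(k)$ have distinct eigenvalues, permuted by Frobenius with the cycle type of $w\in\mathfrak S_n$. Let $T$ be its centralizer. Let $s+\nu\in\mathfrak{gl}_n(k)$ be a Jordan decomposition, and let $G_s$ be the centralizer of $s$. Writing $Q$ for Green functions, the formula is

$$\sum_{x'\sim x}\psi\big(\operatorname{tr}x'(s+\nu)\big)=\frac{\operatorname{sgn}(w)\,q^{\binom n2}}{|G_s(k)|}\sum_{\substack{y\in G(k)\\y^{-1}sy\in k[x]}}Q^{G_s}_{yTy^{-1}}(1+\nu)\,\psi(\operatorname{tr}xy^{-1}sy).\tag{5.1}$$

We also use two properties of the Deligne–Lusztig character $R_w=R_T^G(1)$ [DL, 4.2, 7.14.1, 8.2]. First, for $s$ invertible,

$$R_w\big(s(1+\nu)\big)=\frac1{|G_s(k)|}\sum_{\substack{y\in G(k)\\y^{-1}sy\in k[x]}}Q^{G_s}_{yTy^{-1}}(1+\nu).\tag{5.2}$$

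Second, the average of $R_w$ over a Young subgroup is the permutation character on the flags of the corresponding type.

**Proposition 5.1.**

$$q^\gamma D(z)=\frac{z^{1-\gamma}}{|\mathfrak S_\mu|}\sum_{w\in\mathfrak S_\mu}\operatorname{sgn}(w)\sum_{a\in A_{\tau_w}(k)}Z_H(C_a,z).$$

*Proof.* Fix a bundle $E$ of rank $n$ and any degree, and trivialize its fibres over $S$. Let $n_w(E)$ be the number of $\theta:E\to E\otimes\omega(S)$ with characteristic polynomial in $A_{\tau_w}$. Choose matrices $x_v\in\mathfrak{gl}_n(k)$ with the eigenvalues prescribed by $\tau_w$.

By Serre duality, a tuple $(x'_v)$ is the residue of some $\theta$ if and only if $\sum_v\operatorname{tr}(x'_v\phi_v)=0$ for all $\phi\in\operatorname{End}E$. In that case there are $q^{h^1(\mathcal End E)}$ such $\theta$. By orthogonality of characters and Riemann–Roch,

$$n_w(E)=q^{n^2(g-1)}\sum_{\phi\in\operatorname{End}E}\ \prod_v\ \sum_{x'\sim x_v}\psi(\operatorname{tr}x'\phi_v).$$

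Write $\phi=s+\nu$, insert (5.1), and group the terms according to the Jordan pair $(B,\nu)$ with $B=k[s]$. The centralizers, and the conditions on the elements $y_v$, depend only on $B$. For fixed $(y_v)$, the element $s$ therefore enters only through $\psi(l(s))$, where

$$l(s)=\sum_v\operatorname{tr}(x_vy_v^{-1}s_vy_v).$$

The linear form $l$ vanishes on $k$. It is nonzero on every other subalgebra $B'\subset B$. Indeed, $B'\otimes\overline k$ contains an idempotent of constant rank $m$ with $0<m<n$, and $l$ is nonzero on it because $\tau_w$ is generic. By Möbius inversion,

$$\sum_{k[s]=B}\psi(l(s))=q\,m(B).$$

Since $q$ is large, each étale subalgebra $B\subset\operatorname{End}E$ is generated by a unit $s_B$. Using (5.2), we obtain

$$\operatorname{sgn}(w)\,n_w(E)=q^\gamma\sum_{(B,\nu)}m(B)\prod_vR_{w_v}\big(s_{B,v}(1+\nu_v)\big).$$

Average this over $\mathfrak S_\mu$. The product becomes the number of flags of type $\mu$ preserved by $B$ and $\nu$. We sum over the flags first, and apply Lemma 3.1. The orbit of a flag under $\operatorname{Aut}E$ has $|\operatorname{Aut}E|/|\operatorname{Aut}\mathbf E|$ elements, so

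$$\frac1{|\mathfrak S_\mu|}\sum_w\operatorname{sgn}(w)\,\frac{(q-1)\,n_w(E)}{|\operatorname{Aut}E|}=q^\gamma\cdot\#\{\text{absolutely indecomposable }\mathbf E\text{ over }E\}/\!\cong.\tag{5.3}$$

A pair $(E,\theta)$ with geometrically integral spectral curve has automorphism group $k^\times$. So the fraction $(q-1)n_w(E)/|\operatorname{Aut}E|$ counts isomorphism classes of pairs. Equivalently, it counts the points $a\in A_{\tau_w}(k)$ together with a rank one torsion-free sheaf $\mathcal F$ on $C_a$ whose direct image is $E$.

The curve $C_a$ is Gorenstein. By duality, such a sheaf with a line in $H^0(\mathcal F)$ is the same as an ideal of colength $\chi(\mathcal F)+\gamma-1$. It remains to multiply (5.3) by $z^{\chi(E)}(q^{h^0(E)}-1)/(q-1)$ and sum over $E$. ∎

### 5.2. Sending the residues to zero

Let $Y$ be the variety of points of $M'$ together with complete flags in the $E_v$ preserved by the residues. The eigenvalues on the graded pieces define a map $Y\to\mathfrak t_0$.

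By Lemma 2.5, the map $Y\to M'\times\mathfrak t_0$ is, locally in the smooth topology, a smooth pullback of the Grothendieck–Springer map $\widetilde{\mathfrak g}_0\to\mathfrak g_0\times\mathfrak t_0$. The following facts of Springer theory [BM] therefore carry over.

1. The map $Y\to\mathfrak t_0$ is smooth, and its fibre $Y_0$ over $0$ has dimension $2\gamma$. Where the eigenvalues of each residue are distinct, $Y\to M'$ is the étale map which orders them.
2. The map $Y\to M'\times\mathfrak t_0$ is small and birational onto its image, which is $\mathfrak S$-stable. So the direct image $\mathcal G$ of the constant sheaf is the intersection complex of that image, and is $\mathfrak S$-equivariant.
3. The summand of $\mathcal G|_{M'\times0}$ on which $\mathfrak S_\mu$ acts by the sign is the direct image of $\overline{\mathbb Q}_\ell(-b)[-2b]$ along $M\to M'$.

To see (3), first pass from complete flags to flags of type $\mu$. This map is pulled back from the Springer resolution of the Levi subgroup. The sign component of that Springer sheaf is supported at $0$, where it is the top cohomology of a flag variety of dimension $b$.

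**Proposition 5.2.** *For every $j$,*

$$\frac1{|\mathfrak S_\mu|}\sum_{w\in\mathfrak S_\mu}\operatorname{sgn}(w)\sum_{a\in A_{\tau_w}(k)}\operatorname{tr}(F\mid K_j(h')_a)=q^b\operatorname{tr}\big(F\mid H_c^*(\overline A,K_j(h))\big).$$

*Proof.* Let $f:Y\to A\times\mathfrak t_0$ be the natural projective map, and put $K=K_j(f)$. By (2), $K$ is $\mathfrak S$-equivariant. It is also equivariant for the scaling of $\theta$, which acts on $A\times\mathfrak t_0$ with positive weights.

Fix $w$. We use $wF$ as the Frobenius of a twisted form of $A\times\mathfrak t_0$ and of $K$. For $\tau$ fixed by $w\circ\mathrm{Fr}$, put

$$\Theta(\tau)=\operatorname{tr}\big(wF\mid H_c^*(\overline A\times\{\tau\},K)\big).$$

If $\tau$ is generic, then (1) and the trace formula give

$$\Theta(\tau)=\sum_{a\in A_\tau(k)}\operatorname{tr}(F\mid K_j(h')_a).$$

This is unchanged when $\tau$ is scaled by $k^\times$. Let $\mathfrak d\subset\overline{\mathfrak t}_0$ be the line through $\tau_w$. Its fixed points are the multiples of $\tau_w$ by elements of $k$, so

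$$\operatorname{tr}\big(wF\mid H_c^*(\overline A\times\mathfrak d,K)\big)=\Theta(0)+(q-1)\Theta(\tau_w).$$

By (1), Lemma 2.1 applies to both inclusions $\overline A\times0\subset\overline A\times\mathfrak d\subset\overline A\times\overline{\mathfrak t}_0$. Together with Fact 2.2, it gives natural isomorphisms

$$R\Gamma_c(\overline A\times\mathfrak d,K)\cong o^!(K|_{A\times\mathfrak d})\cong o^!(K|_{A\times0})(-1)[-2]\cong R\Gamma_c(\overline A\times0,K)(-1)[-2].$$

These commute with $wF$, so the same trace equals $q\,\Theta(0)$. Hence $\Theta(\tau_w)=\Theta(0)$.

The left hand side of the proposition is therefore the trace of $F$ on the sign component of $H_c^*(\overline A\times0,K)$ for $\mathfrak S_\mu$. By Lemma 2.1, $K|_{A\times0}=K_j(Y_0\to A)$. Since $2\gamma-2b=\dim M$, fact (3) identifies its sign component with $K_j(h)(-b)[-2b]$. ∎

## 6. Main theorems

**Proposition 6.1.** *With no assumption on the size of $q$,*

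$$z^{N-1}(1-z)(1-qz)\,D(z)=q^{-N}\sum_jz^{j+N}\operatorname{tr}\big(F\mid H_c^*(\overline A,K_j(h))\big).\tag{6.1}$$

*Proof.* By Lemma 2.5, Proposition 2.4 applies to $h'$ over the locus of integral spectral curves. For large $q$, we obtain (6.1) by combining it with Propositions 5.1 and 5.2.

In general, replace $k$ by its extension $k_r$ of degree $r$, and compose the characters with the norm. They remain generic, so (6.1) holds over $k_r$ for all large $r$. We now study its dependence on $r$.

Fix $e$. By Lemma 3.2, the geometrically indecomposable parabolic bundles with $\chi(E)=e$ lie in a stack $[R/\mathrm{GL}_m]$ with $R$ of finite type. They form a constructible subset $R'\subset R$, since the complement is the image of the scheme of nontrivial idempotents.

Multiply the coefficient of $z^e$ in $D$ over $k_r$ by $(q^r-1)\,|\mathrm{GL}_m(k_r)|$. The result is the number of triples over $k_r$ consisting of a point of $R'$, an automorphism and a nonzero section. This is the number of $k_r$-points of a constructible set.

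Consequently, each coefficient of the difference of the two sides of (6.1), multiplied by a nowhere vanishing function of $r$, is a finite sum $\sum n_\alpha\alpha^r$ with all $\alpha\ne0$. Such a sum vanishes for all $r$ if it vanishes for large $r$. ∎

*Proof of Theorems 1.1 and 1.2.* Put $\mathcal P^j=K_j(h)[2N+j]$. Its Verdier dual is $\mathcal P^{-j}(2N)$. By the relative hard Lefschetz theorem [BBD, 5.4.10], $\mathcal P^{-j}\cong\mathcal P^j(j)$. Hence

$$\operatorname{tr}\big(F\mid H_c^*(\overline A,K_j(h))\big)=q^{2N+j}\operatorname{tr}\big(F^{-1}\mid H^*(\overline A,K_j(h))\big).$$

Put $i=j+N$. Theorem 4.1 and Proposition 6.1 now give

$$\sum_{\sigma\in\mathcal L^F}\frac{\det(1-zF\mid T_\sigma)}{\det(1-F\mid T_\sigma)}=\sum_{i,m}(-1)^mz^i\operatorname{tr}\big(F^{-1}\mid\mathrm{Gr}_i^PH^m(\overline M)(i)\big).$$

Formula (1.2) is the coefficient of $(-z)^i$. ∎

*Proof of Corollary 1.3.* Since $M$ is smooth, $H^m(\overline M)$ has weights at least $m$. By Fact 2.2 it is also the cohomology of the projective variety $h^{-1}(0)$, so its weights are at most $m$. The eigenvalues of $F^{-1}$ on $\mathrm{Gr}_i^PH^{i+j}(\overline M)(i)$ therefore have absolute value $q^{(i-j)/2}$.

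Now apply Theorem 1.2 over each $k_r$. For fixed $i$, eigenvalues belonging to different $j$ have different absolute values, so they cannot cancel. ∎

## 7. Appendix: rank two

We prove Proposition 1.4 by computing $D(z)$ directly. Here $N=4g-3$, and the flag is trivial.

An étale subalgebra $B\neq k$ of $\operatorname{End}E$ is isomorphic to $k\times k$ or to $k_2$. It has $m(B)=-1$, and it commutes with no nonzero nilpotent. Let $n_1(E)$ be the number of nonzero nilpotent endomorphisms. Let $n_2(E)$ and $n_3(E)$ be the numbers of subalgebras isomorphic to $k\times k$ and to $k_2$. By Lemma 3.1,

$$D(z)=\sum_E\frac{(q^{h^0(E)}-1)\,z^{\chi(E)}}{|\operatorname{Aut}E|}\big(1+n_1(E)-n_2(E)-n_3(E)\big).$$

We use repeatedly the identity $\sum_L(q^{h^0(L)}-1)z^{\deg L}=(q-1)Z(z)$, where $L$ runs over line bundles.

A rank two bundle with an action of $k_2$ is a line bundle on $X\otimes k_2$. Each subalgebra gives two such actions. So the sum weighted by $n_3$ is $\frac12z^{2-2g}Z(z)Z(-z)$.

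The other three sums can be written over pairs of line bundles $(L,L')$, where $E$ is an extension of $L'$ by $L$. Each pair has weight $z^{\chi(L)+\chi(L')}/(q-1)^2$. Put

$$u=q^{h^0(L)}-1,\qquad u'=q^{h^0(L')}-1,\qquad\Lambda=L\otimes L'^{-1}.$$

To rearrange the sums, fix $\chi(E)$ and a large integer $T$. We retain only those $E$ whose line subbundles all satisfy $\deg\Lambda\le T$. By Lemma 3.2 this does not change $D$. For large $T$, it restricts each of the three sums to the pairs with $\deg\Lambda\le T$. The summands are as follows.

* **The term $1$.** A nonzero section generates a line subbundle $L$. The summand is $u\,q^{-\chi(\Lambda)}$.
* **The term $n_1$.** A nonzero nilpotent has a kernel $L$, and is given by a nonzero map $L'\to L$. Each nonzero section of $L'$ induces a surjection $\operatorname{Ext}^1(L',L)\to H^1(L)$. So the average of $q^{h^0(E)}-1$ over all extensions is $u+q^{\chi(L)}u'$. The summand is $(q^{h^0(\Lambda)}-1)\,q^{-\chi(\Lambda)}(u+q^{\chi(L)}u')$.
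* **The term $n_2$.** The summand is $\frac12(uu'+u+u')$. By symmetry we may replace it with $\frac12uu'+u$.

With their signs, these add up to

$$u\,(q^{h^1(\Lambda)}-1)+q^{\deg L'}u'\,(q^{h^0(\Lambda)}-1)-\tfrac12uu'.$$

The cutoff is now irrelevant. We sum the three terms over $(L,\omega\otimes\Lambda^{-1})$, $(L',\Lambda)$ and $(L,L')$ respectively. Including the contribution of $n_3$, we find

$$D(z)=Z(z)\Big(z^{4-4g}Z(z^2)+z^{2-2g}Z(qz^2)-z^{2-2g}\,\frac{Z(z)+Z(-z)}2\Big).$$

Since $L_\sigma(z)=Z(z)\,L(z,\operatorname{End}^0\sigma)$, Proposition 1.4 follows from Theorem 4.1. ∎
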